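\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dK}{d_{\mathrm{K}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Matching moments and the Kolmogorov distance for polynomials of multivariate normal random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

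\begin{document}
\maketitle

\begin{abstract}
Let $\Z$ be a standard normal vector in $\R^d$ and let $g:\R^d\to\R$ be a polynomial of degree $q$. Suppose that all we know about a random vector $\W$ is that its mixed moments up to order $k$ are those of $\Z$. We prove that the Kolmogorov distance between $g(\W)$ and $g(\Z)$ is at most $Cq\log^2(2q)/\sqrt{k}$, where $C$ is an absolute constant. No independence is assumed, and the bound involves neither the dimension nor the coefficients of $g$. The distance can be of order $q/\sqrt{k}$, so the rate in $k$ is optimal for every degree, and the dependence on $q$ is optimal up to the logarithm. The best earlier dimension-free bound known to us for general $q$ has exponent $1/(4q7^q)$ in place of $1/2$. We also treat moments that match only approximately, and deduce a dimension-free method of cumulants. Applications are given to polynomials of standardised sums with limited independence, to joint distributions, and to lower bounds for statistical tests that threshold a polynomial.
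\end{abstract}

\section{Introduction}

\subsection{Normal approximation by matching moments}

In the late nineteenth century, Chebyshev, Markov and Stieltjes found a way to compare a random variable $W$ with a standard normal variable $Z$ that uses no information on how $W$ is generated. If $\E W^j=\E Z^j$ for $1\le j\le k$, then their inequalities (see \cite{akhiezer}) give
\begin{equation}\label{cms}
\dK(W,Z):=\sup_{t\in\R}|\Prob(W\le t)-\Prob(Z\le t)|\le \frac{C}{\sqrt k}.
\end{equation}
The argument has two parts. One first places the indicator of a half-line between two polynomials $R_-$ and $R_+$ of degree at most $k$. These have the same expectations under both laws, so it remains to estimate $\E[R_+(Z)-R_-(Z)]$.

Matching moments also play a part in Stein's method \cite{stein}. Let $\Z$ be a standard normal vector in $\R^d$. The approach of Barbour \cite{barbour} and G\"otze \cite{gotze} to approximation by $\Z$ rests on the Ornstein--Uhlenbeck generator and its semigroup,
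\begin{equation}\label{ou}
\mathcal{L}f(\w)=\Delta f(\w)-\w^T\nabla f(\w),\qquad T_t=\e^{t\mathcal L}.
\end{equation}
The Stein equation $\mathcal Lf=h-\E h(\Z)$ is solved by integrating the semigroup. When $\W$ is a sum of independent terms, each matching moment of the summands removes one term from a Taylor expansion of $\E\mathcal Lf(\W)$.

\subsection{Functions of multivariate normal random variables}

Many statistics take the form $g(\W)$ with $\W$ approximately normal. Often $g$ is a polynomial, as it is for chi-square, variance-gamma and Hermite limits. Gaunt \cite{gaunt} developed Stein's method for such statistics; see also \cite{gs}. He took $W_j=n^{-1/2}\sum_{i=1}^nX_{ij}$, with independent $X_{ij}$ whose first $p$ moments are normal, and obtained the optimal rate $n^{-(p-1)/2}$ for smooth test functions. His work shows that matching moments govern the approximation of $g(\W)$, whatever the law of $g(\Z)$ may be. It also points out three restrictions: the summands are independent, the test functions are smooth, and the bounds deteriorate with $d$. The invariance principle \cite{moo,hao} gives Kolmogorov bounds that can be free of the dimension, but it again uses independence, and its exponents are of order $1/q$ for polynomials of degree $q$.

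We ask whether, for polynomial $g$, matching moments of $\W$ suffice by themselves. Does (\ref{cms}) extend to $g(\W)$ and $g(\Z)$, uniformly in the dimension and in the polynomial?

This question has been studied in the theory of pseudorandomness, usually under the stronger hypothesis that any $k$ coordinates of $\W$ are independent standard normal variables. For the linear case on the discrete cube, see \cite{dgjsv}. For $q=2$, Diakonikolas, Kane and Nelson \cite{dkn} obtained the rate $k^{-1/8}$. For general $q$, Kane \cite{kanek} proved that
\begin{equation}\label{kane}
\dK(g(\W),g(\Z))\le C_q\,k^{-1/(4q7^q)}.
\end{equation}
Slot, Tiegel and Wiedmer \cite{stw} extended (\ref{kane}), with essentially the same exponent, to vectors that only match moments. Klivans, Stavropoulos and Vasilyan \cite{ksv} showed that a number of moments polynomial in $q$ is enough if it may also grow polynomially with the dimension. We know of no dimension-free improvement of (\ref{kane}) for general $q$.

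There are two obstacles. First, the law of $Z^3$ is not determined by its moments \cite{berg}, so $R_\pm$ cannot in general be taken to be polynomials in $g$. Second, $g(\Z)$ may put mass of order $\varepsilon^{1/q}$ on an interval of length $\varepsilon$ (see \cite{cw}), so smoothing the test function at a fixed scale costs a factor $q$ in the exponent.

We get round the first obstacle by completing a square. If $\psi$ is a rational function with denominator $h$, then for every polynomial $p$,
\begin{equation}\label{square}
\psi^2\ \ge\ \psi^2-(\psi-hp)^2=2(\psi h)p-h^2p^2,
\end{equation}
and the right-hand side is a polynomial. Thus any good \emph{mean square} approximation of $\psi/h$, with weight $h^2$, yields a polynomial that lies below $\psi^2$ \emph{at every point}. The sign of $g$ can be recovered from an integral of such squares over all scales. For the second obstacle, we replace $h$ by a dominating function built from the derivatives of $g$, which adapts to the local scale of $g$. The weighted approximation problem is then solved by estimating the semigroup (\ref{ou}) in the presence of this dominating function.

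\subsection{Summary of results}

Section \ref{sec2} contains the analytic estimates. We bound the Ornstein--Uhlenbeck semigroup at complex times in norms weighted by dominating functions. From this we obtain a weighted polynomial approximation theorem whose constants do not depend on $d$ (Proposition \ref{jackson}).

In Section \ref{sec3}, we construct the polynomials $R_\pm$ (Proposition \ref{sandwich}) and prove our main result, Theorem \ref{main}. If the mixed moments of $\W$ and $\Z$ agree up to order $k$, then every polynomial $g$ of degree $q$ satisfies
\[
\dK(g(\W),g(\Z))\le\frac{Cq\log^2(2q)}{\sqrt k}.
\]
Proposition \ref{lower} gives a lower bound of order $\min\{1,q/\sqrt k\}$. We do not know whether the factor $\log^2(2q)$ can be removed. Theorem \ref{robust} allows the moments to match approximately, and Theorem \ref{cumulants} turns bounds on cumulant tensors into Kolmogorov bounds that are optimal up to logarithms.

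Section \ref{secex} gives three examples. The first returns to the sums of \cite{gaunt}, with limited independence and growing dimension. The second concerns several polynomials at once. The third shows that, for a normal null hypothesis, a bound on the low-degree likelihood ratio rules out all tests that threshold a polynomial of somewhat lower degree.

Throughout, $|\cdot|$ is the Euclidean norm of a vector or the Hilbert--Schmidt norm of a tensor, and $\|f\|_r=(\E|f(\Z)|^r)^{1/r}$. We write $\mathcal P_N$ for the polynomials on $\R^d$, scalar or vector-valued, of degree at most $N$. Unless we say otherwise, $C$ and $c$ are positive absolute constants that may change from line to line.

\section{Bounds for the Ornstein--Uhlenbeck semigroup with dominating functions}\label{sec2}

\subsection{Preliminary results}

We first show that a polynomial is seldom much smaller than its derivatives. This principle, and its proof by rotation, are due to Kane \cite{kaneprg,kanestr}; ratios of successive derivative tensors are also used in \cite{km}. We include proofs because we need a nearly linear dependence on the degree.

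\begin{lemma}\label{ratio}
Let $V$ be a polynomial map of degree at most $q$ from $\R^d$ to a Euclidean space. Then, for $\lambda>0$,
\[
\Prob\big(|\nabla V(\Z)|>\lambda|V(\Z)|\big)\le Cq/\lambda .
\]
\end{lemma}

\begin{proof}
Let $f\not\equiv0$ be a real trigonometric polynomial of degree at most $q$. After reflecting zeros in the unit circle, we can write $|f(\theta)|$ as a constant multiple of $\prod_{l=1}^m|a_l-\e^{\ii\theta}|$, with $m\le2q$ and $|a_l|\ge1$. The function $H(z)=\sum_l(a_l+z)/(a_l-z)$ has non-negative real part in the unit disc, $H(0)=m$, and $f'(\theta)/f(\theta)=\frac12\im H(\e^{\ii\theta})$. We use the classical argument for Kolmogorov's weak type inequality. The bounded harmonic function $\re(H/(H+2\lambda))$ is non-negative, is at least $1/2$ where $|H|\ge2\lambda$, and equals $m/(m+2\lambda)$ at the origin. Hence $\{|f'|>\lambda|f|\}$ has normalised measure at most $2q/\lambda$. This is also true if $f\equiv0$.

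Now let $\Z'$ and $\boldsymbol\xi$ be standard normal vectors in $\R^d$ and in the target space, with $\Z,\Z',\boldsymbol\xi$ independent. Take $f(\theta)=\langle V(\Z\cos\theta+\Z'\sin\theta),\boldsymbol\xi\rangle$. The law of $(f(\theta),f'(\theta))$ does not depend on $\theta$, so
\[
\Prob(|f'(0)|>\lambda|f(0)|)\le2q/\lambda .
\]
Given $\Z$, the variable $f'(0)$ has second moment $|\nabla V(\Z)|^2$ and fourth moment at most $9|\nabla V(\Z)|^4$. By the Paley--Zygmund inequality, $|f'(0)|\ge\frac12|\nabla V(\Z)|$ with conditional probability at least $1/16$. By Chebyshev's inequality, $|f(0)|>6|V(\Z)|$ with conditional probability at most $1/36$. Since $\frac1{16}-\frac1{36}>\frac1{32}$, we get $\Prob(|\nabla V(\Z)|>12\lambda|V(\Z)|)\le64q/\lambda$.
\end{proof}

For a polynomial $g$ of degree $q\ge1$ and a number $\delta>0$, put
\begin{equation}\label{defD}
D=D_\delta=\sum_{j=1}^q\delta^{2j}|\nabla^jg|^2,\qquad \omega=\frac{D}{g^2+D}.
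\end{equation}
The tensor $\nabla^qg$ is a non-zero constant, so $D>0$ and $0<\omega\le1$.

\begin{lemma}\label{layer}
We have $\E\,\omega(\Z)\le C\delta q\log(2q)$.
\end{lemma}

\begin{proof}
For $1\le j\le q$, let $\rho_j=\delta|\nabla^jg(\Z)|/|\nabla^{j-1}g(\Z)|$, which is almost surely well defined. Then $D/g^2=\sum_j\rho_1^2\cdots\rho_j^2$ at the point $\Z$. Lemma \ref{ratio} gives $\Prob(\rho_j>x)\le C\delta q/x$. Integrating this tail, we find that
\[
\E\min\{1,\rho_1^2\}\le C\delta q,\qquad \E S_j\le Cj\delta q,\quad\text{where } S_j=\sum_{i=1}^j\log^+(2\e\rho_i).
\]
If $S_j>j$ for some $j\le q$, then $S_{j'}>j'/2$ for some $j'\le q$ that is either a power of two or equal to $q$. By Markov's inequality, this has probability at most $C\delta q\log(2q)$. On the complementary event,
\[
\rho_2\cdots\rho_j\le(2\e)^{1-j}\e^{S_j}\le \e\,2^{1-j}\qquad(1\le j\le q),
\]
and therefore $\omega(\Z)\le\min\{1,10\rho_1^2\}$. The result follows.
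\end{proof}

\subsection{General bounds for the semigroup}

For the rest of Section \ref{sec2}, let $P_1,\dots,P_M$ be strictly positive polynomials on $\R^d$ such that
\begin{equation}\label{loglip}
|\nabla P_l|\le LP_l,\qquad l=1,\dots,M,
\end{equation}
for some $L>0$. We call these dominating functions. For $v=(v_1,\dots,v_M):\R^d\to\mathbb C^M$, write $Pv=(P_lv_l)_l$ and $P\nabla v=(P_l\nabla v_l)_l$.

If $v$ is a polynomial and $v^{(m)}$ is the part of degree $m$ in its Hermite expansion, then $T_zv=\sum_m\e^{-mz}v^{(m)}$. This finite sum is defined for all complex $z$ and has period $2\pi\ii$. The next lemma is an energy estimate of the kind used for weighted heat semigroups (see \cite{davies}).

\begin{lemma}\label{energy}
Let $1\le r\le2$ and let $v:\R^d\to\mathbb C^M$ be a polynomial.

(i) If $z=t\e^{\ii\phi}$ with $t\ge0$, and $\kappa:=r\cos\phi-(r-1)>0$, then
\[
\|PT_zv\|_{2r}\le\exp(4L^2t/\kappa)\,\|Pv\|_{2r}.
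\]

(ii) If $0\le t\le2L^{-2}$, then $\|P(T_tv-v)\|_{2r}\le CL^{-1}\|P\nabla v\|_{2r}$.
\end{lemma}

\begin{proof}
Let $f,y$ be polynomials with values in $\mathbb C^M$, and put $Y=Py$. The map $Y\mapsto|Y|^{2r-2}Y$ is continuously differentiable, so Gaussian integration by parts gives
\[
\mathcal E(f,y):=-\E\Big[|Y|^{2r-2}\sum_lP_l^2\,\bar y_l\,\mathcal Lf_l\Big]
=\E\sum_l\nabla f_l\cdot\nabla\big(|Y|^{2r-2}P_l^2\bar y_l\big).
\]
Here all functions are evaluated at $\Z$ and the dot product is bilinear. Where $Y\ne0$, set $\xi(f)=|Y|^{-1}\sum_lP_l^2\bar y_l\nabla f_l$, so that $|\xi(f)|\le|P\nabla f|$. By (\ref{loglip}), $\nabla|Y|$ differs from $\re\xi(y)$ by a vector of length at most $L|Y|$. Expanding the gradient and using (\ref{loglip}) again, we obtain
\begin{equation}\label{form}
\mathcal E(f,y)=\E\Big[|Y|^{2r-2}\Big\{\sum_lP_l^2\nabla f_l\cdot\nabla\bar y_l+2(r-1)\,\xi(f)\cdot\re\xi(y)+\Theta\Big\}\Big],
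\end{equation}
where $|\Theta|\le2rL|P\nabla f||Y|$. Every complex number $x$ satisfies $\re(\e^{\ii\phi}x)\re x\ge-\frac12(1-\cos\phi)|x|^2$. Applying this to the coordinates of $\xi(y)$ gives
\begin{equation}\label{coercive}
-\re\big(\e^{\ii\phi}\mathcal E(y,y)\big)\le\E\Big[|Y|^{2r-2}\big(-\kappa|P\nabla y|^2+4L|P\nabla y||Y|\big)\Big].
\end{equation}

(i) Take $y=T_{t\e^{\ii\phi}}v$. The left-hand side of (\ref{coercive}) is then $\frac1{2r}\frac{\dd}{\dd t}\E|Y|^{2r}$, and the right-hand side is at most $4L^2\kappa^{-1}\E|Y|^{2r}$. Integrate in $t$.

(ii) Take $y=T_tv-v$, so that $\partial_ty=\mathcal Ly+\mathcal Lv$. We use (\ref{coercive}) with $\phi=0$ and (\ref{form}) with $f=v$, followed by Young's inequality:
\begin{align*}
\frac1{2r}\frac{\dd}{\dd t}\E|Y|^{2r}
&\le\E\Big[|Y|^{2r-2}\big(-|P\nabla y|^2+4L|P\nabla y||Y|+3|P\nabla v||P\nabla y|+4L|P\nabla v||Y|\big)\Big]\\
&\le C\,\E\Big[|Y|^{2r-2}\big(L^2|Y|^2+|P\nabla v|^2\big)\Big]
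\le CL^2\Big(\E|Y|^{2r}+L^{-2r}\|P\nabla v\|_{2r}^{2r}\Big).
\end{align*}
Since $Y=0$ at $t=0$, Gronwall's inequality completes the proof.
\end{proof}

\subsection{Bounds for polynomial approximation}

We now combine Lemma \ref{energy} with the maximum principle. The idea of deducing decay on high frequencies from bounds at complex times comes from Mendel and Naor \cite{mn}, who treated unweighted norms on the discrete cube; see also \cite{ei}.

\begin{proposition}\label{jackson}
There is an absolute constant $C_0$ with the following property. Assume (\ref{loglip}) and one of the conditions below.

(a) $1<r\le2$, $L\ge1$ and $N\ge C_0(r-1)^{-2}L^{2r}$.

(b) $r=1$ and $N\ge C_0L^2\log^2(2q)$, where $q\ge1$ is such that, for each $\sigma\ge1$, there are polynomials $P_l^\sigma$ with
\begin{equation}\label{family}
P_l\le P_l^\sigma\le\sigma^{2q}P_l,\qquad|\nabla P_l^\sigma|\le(L/\sigma)P_l^\sigma .
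\end{equation}

Then, for every bounded $C^1$ function $u:\R^d\to\R^M$ with bounded gradient, there is a real $p\in\mathcal P_N$ such that
\[
\|P(u-p)\|_{2r}\le CL^{-1}\|P\nabla u\|_{2r}.
\]
\end{proposition}

\begin{proof}
Give the $\mathbb C^M$-valued polynomials the norm $\|Pv\|_{2r}$. Let $K(z)$ be the operator norm of $T_z$, and let $E_N(v)$ be the distance from $v$ to $\mathcal P_N$. Put
\[
\eta=1-\frac1r,\quad A=100\quad\text{in case (a)};\qquad
\eta=\frac1{\log(8q)},\quad A=\frac q{L^2}\quad\text{in case (b)}.
\]
In both cases $0<\eta\le\frac12$ and $AL^2\ge1$. Let $\beta=1-\eta$ and define, with principal branches,
\[
\Phi(\zeta)=\zeta^{\beta}(\zeta+A)^{\eta},\qquad\re\zeta\ge0 .
\]
Then $\re\Phi\ge0$, and $\Phi(\zeta)-\zeta$ is bounded.

\emph{Step 1: the boundary values.} We claim that, for $z=\Phi(\pm\ii A\theta)$ with $\theta>0$,
\begin{equation}\label{boundary}
\log K(z)\le C_1\eta^{-1}AL^2\theta^\beta,
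\end{equation}
where $C_1$ is absolute. We have
\begin{equation}\label{polar}
|z|=A\theta^\beta(1+\theta^2)^{\eta/2},\qquad\frac{\re z}{|z|}=\sin\big(\eta\arctan(1/\theta)\big),
\end{equation}
and consequently
\begin{equation}\label{xbound}
x:=\frac{|z|^2}{A\re z}\le C\eta^{-1}\theta^\beta(1+\theta)^2 .
\end{equation}

In case (b), apply Lemma \ref{energy}(i) to the dominating functions $P_l^\sigma$. By (\ref{family}), $K(z)\le\sigma^{2q}\exp(4qx/\sigma^2)$. The choice $\sigma^2=1+x$ gives
\[
\log K(z)\le5q\log(1+x)\le Cq\big(\eta^{-1}\theta^\beta+\log(1+\theta)\big).
\]
This proves (\ref{boundary}), because $\log(1+\theta)\le2\theta^\beta$ and $q=AL^2$.

In case (a), $\kappa=r(\cos\phi-\eta)$, so Lemma \ref{energy}(i) shows that
\begin{equation}\label{sector}
\log K(z')\le20L^2|z'|^2/\re z'\qquad\text{whenever }\re z'\ge\tfrac54\eta|z'|>0 .
\end{equation}
If $\theta\le1/10$, then $\re z/|z|\ge\sin(1.47\eta)\ge\frac54\eta$, and (\ref{boundary}) follows from (\ref{xbound}) and (\ref{sector}). If $\theta\ge1/10$, then (\ref{polar}) gives $\re z\le C$ and
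\[
\re z\ge0.9\,A\eta\,\theta\arctan(1/\theta)\ge13\eta .
\]
Choose $z'\in z+2\pi\ii\mathbb Z$ with $|\im z'|\le\pi$. Then $\frac54\eta|z'|\le\frac58\re z+\frac54\pi\eta\le\re z'$. By periodicity and (\ref{sector}), $\log K(z)\le CL^2/\eta$, and (\ref{boundary}) holds here too.

\emph{Step 2: a contraction modulo $\mathcal P_N$.} Let $v$ be a polynomial of norm at most one, and let $\Lambda$ be a linear functional of norm at most one that vanishes on $\mathcal P_N$. Then $f(z)=\Lambda(T_zv)$ is a finite linear combination of the functions $\e^{-mz}$ with $m>N$. Therefore
\[
F(\zeta)=f(\Phi(\zeta))\exp\big(N\zeta-C_1\eta^{-2}AL^2(\zeta/A)^\beta\big)
\]
is bounded and continuous on $\re\zeta\ge0$, and holomorphic in the interior. As $\re(\pm\ii\theta)^\beta\ge\eta\theta^\beta$, inequality (\ref{boundary}) gives $|F|\le1$ on the imaginary axis. By the Phragm\'en--Lindel\"of principle, $|F|\le1$ in the half-plane.

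Take $\zeta_0=A(AL^2)^{-1/\beta}\le A$ and $t=\Phi(\zeta_0)$. Then $0<t\le2L^{-2}$ and $|f(t)|\le\exp(C_1\eta^{-2}-N\zeta_0)$. Now $1/\zeta_0=L^2(AL^2)^{\eta/\beta}$ is at most $100L^{2r}$ in case (a), and at most $\e^2L^2$ in case (b). So $|f(t)|\le\frac12$ if $C_0$ is large enough. By the Hahn--Banach theorem, $E_N(T_tv)\le\frac12\|Pv\|_{2r}$ for every polynomial $v$. Since $T_t$ preserves $\mathcal P_N$, it follows that $E_N(T_tv)\le\frac12E_N(v)$.

\emph{Step 3: conclusion.} For a polynomial $v$, Step 2 gives $E_N(v)\le\|P(v-T_tv)\|_{2r}+\frac12E_N(v)$. By Lemma \ref{energy}(ii),
\[
E_N(v)\le CL^{-1}\|P\nabla v\|_{2r}.
\]
Polynomials are dense in the Gaussian Sobolev spaces (see \cite[Chapter 1]{nualart}), so we can make $\|u-v\|_8+\|\nabla(u-v)\|_8$ arbitrarily small. By H\"older's inequality, the last display then passes to $u$. The distance $E_N(u)$ is attained because $\mathcal P_N$ has finite dimension, and we may take the real part of a minimiser.
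\end{proof}

\section{Bounds for the Kolmogorov distance between $g(\W)$ and $g(\Z)$}\label{sec3}

\subsection{Preliminary lemmas}

For $s>0$ and $x\in\R$, let
\[
\psi_s(x)=\frac{sx}{(x-s)^2+s^2}.
\]
The denominator is at least $(x^2+s^2)/3$. For a positive integer $J$, let $\mu_J$ be the measure with mass $1/J$ at each of the points $\e^{l/J}$, $l\in\mathbb Z$, $|l|\le J^2$.

\begin{lemma}\label{signlem}
For all $b>0$ and $J\ge1$,
\begin{equation}\label{scales}
\int\frac{s^2b}{(b+s^2)^2}\,\dd\mu_J(s)\le C .
\end{equation}
The functions $\Psi_J(x)=\int\psi_s(x)^2\,\dd\mu_J(s)$ are bounded by an absolute constant, and they converge pointwise to
\[
\Psi(x)=c_+\mathbf 1(x>0)+c_-\mathbf 1(x<0),
\]
where $c_+>c_->0$ are absolute constants.
\end{lemma}

\begin{proof}
The integrand in (\ref{scales}) is at most $\exp(-|2\log s-\log b|)$. This gives (\ref{scales}), and taking $b=x^2$ bounds $\Psi_J$. For $x\neq0$, $\Psi_J(x)$ is a Riemann sum, in the variable $\log s$, of a continuous function with exponential decay. It therefore tends to $\int_0^\infty\psi_s(x)^2s^{-1}\dd s$. By scaling, when $\pm x>0$ this integral equals
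\[
c_\pm=\int_0^\infty\frac{s\,\dd s}{((1\mp s)^2+s^2)^2}.
\]
Comparing the integrands shows that $c_+>c_-$.
\end{proof}

We can now construct the polynomials that enclose the indicator function.

\begin{proposition}\label{sandwich}
Let $g:\R^d\to\R$ be a polynomial of degree $q\ge1$, let $k\ge1$, and let $1\le r\le2$. There are $R_-,R_+\in\mathcal P_k$ such that
\[
R_-\le\mathbf 1(g>0)\le\mathbf 1(g\ge0)\le R_+\quad\text{on }\R^d
\]
and
\begin{equation}\label{gap}
\|R_+-R_-\|_r^r\le
\begin{cases}
Cq\log^2(2q)\,k^{-1/2},&r=1,\\[1mm]
C(r-1)^{-1}q\log(2q)\,k^{-1/(2r)},&1<r\le2 .
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
The choice $R_-=0$, $R_+=1$ works whenever the right-hand side of (\ref{gap}) is at least one. So we may assume that $k\ge16q$, and then $N:=\lfloor k/2\rfloor-2q\ge k/4$. Define $L$ by
\[
N=C_0L^2\log^2(2q)\quad\text{if }r=1,\qquad N=C_0(r-1)^{-2}L^{2r}\quad\text{if }r>1.
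\]
It is enough to prove that $\|R_+-R_-\|_r^r\le Cq\log(2q)/L$, and for this we may assume that $L\ge1$. Put $\delta=2/L$, and let $D$ and $\omega$ be as in (\ref{defD}).

\emph{Step 1: the dominating functions.} For $s>0$, let
\[
h_s=(g-s)^2+s^2,\qquad P_s=h_s+D\ge\tfrac13(g^2+D+s^2),\qquad u_s=\frac{sg}{P_s^2}.
\]
The function $P_s$ is the squared length of the vector $(g-s,s,\delta\nabla g,\dots,\delta^q\nabla^qg)$. The derivative of this vector has norm $\sqrt D/\delta$. Hence
\begin{equation}\label{gradP}
|\nabla P_s|\le L\sqrt{DP_s}\le LP_s .
\end{equation}
The same argument shows that $P_s^\sigma=h_s+D_{\sigma\delta}$ satisfies (\ref{family}). From (\ref{gradP}), $|\nabla g|\le\frac12L\sqrt D$ and $g^2\le3P_s$, we obtain
\[
P_s|\nabla u_s|\le\frac{s|\nabla g|}{P_s}+\frac{2s|g||\nabla P_s|}{P_s^2}\le\frac{4Ls\sqrt D}{P_s}.
\]
In particular, for each $s$ both $u_s$ and $\nabla u_s$ are bounded. By (\ref{scales}) with $b=g^2+D$,
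\begin{equation}\label{err1}
\int P_s^2|\nabla u_s|^2\,\dd\mu_J(s)\le CL^2\omega .
\end{equation}
Also $\psi_s(g)-h_su_s=\psi_s(g)(1-h_s^2/P_s^2)$, and $0\le1-h_s^2/P_s^2\le2D/P_s\le6\omega$. So, by Lemma \ref{signlem},
\begin{equation}\label{err2}
\int(\psi_s(g)-h_su_s)^2\,\dd\mu_J(s)\le C\omega .
\end{equation}

\emph{Step 2: a polynomial below $\Psi_J(g)$.} Apply Proposition \ref{jackson} to the families $(P_s)$ and $(u_s)$, indexed by the support of $\mu_J$. All atoms of $\mu_J$ have the same mass, so by (\ref{err1}) there are real polynomials $p_s\in\mathcal P_N$ with
\begin{equation}\label{err3}
\Big\|\int P_s^2(u_s-p_s)^2\,\dd\mu_J(s)\Big\|_r\le C\|\omega\|_r .
\end{equation}
Define
\[
R_J=\int\big(2sg\,p_s-h_s^2p_s^2\big)\,\dd\mu_J(s).
\]
This is a polynomial of degree at most $2(N+2q)\le k$. Since $h_s\psi_s(g)=sg$, identity (\ref{square}) gives
\[
\Psi_J(g)-R_J=\int(\psi_s(g)-h_sp_s)^2\,\dd\mu_J(s)\ge0\quad\text{on }\R^d .
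\]
From (\ref{err2}), (\ref{err3}) and $0<h_s\le P_s$, we conclude that $\|\Psi_J(g)-R_J\|_r\le C\|\omega\|_r$.

\emph{Step 3: passage to the limit.} The sequence $(R_J)$ is bounded in the finite-dimensional space $\mathcal P_k$. A subsequence therefore converges, pointwise and in norm, to some $R\in\mathcal P_k$. By Lemma \ref{signlem}, $R\le\Psi(g)$ on $\R^d$ and $\|\Psi(g)-R\|_r\le C\|\omega\|_r$.

Set $R_-=(R-c_-)/(c_+-c_-)$. The function $(\Psi(g)-c_-)/(c_+-c_-)$ is at most $\mathbf 1(g>0)$, with equality outside the null set $\{g=0\}$. Thus $R_-\le\mathbf 1(g>0)$ everywhere. Since $\omega\le1$, Lemma \ref{layer} gives
\[
\|\mathbf 1(g>0)-R_-\|_r^r\le C\,\E\,\omega(\Z)\le Cq\log(2q)/L .
\]
Finally, let $R_+$ be one minus the polynomial that this construction produces for $-g$.
\end{proof}

To handle moments that match only approximately, we need some notation. Let $\varphi_\alpha$, $\alpha\in\mathbb N_0^d$, be the orthonormal Hermite polynomials, and let $|\alpha|$ denote the total degree. If $\W$ has finite moments of order $k$, put
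\begin{equation}\label{defl}
\ell_m=\sum_{|\alpha|=m}\E[\varphi_\alpha(\W)]\,\varphi_\alpha,\qquad\ell=\ell_1+\dots+\ell_k .
\end{equation}
Then
\begin{equation}\label{repr}
\E R(\W)=\E[R(\Z)(1+\ell(\Z))],\qquad R\in\mathcal P_k .
\end{equation}
We shall use the hypercontractive inequality $\|\ell_m\|_a\le a^{m/2}\|\ell_m\|_2$, valid for $a\ge2$ (see \cite[Section 1.4]{nualart}), together with the following estimate.

\begin{lemma}\label{cumlem}
Let $\W$ have mean zero, identity covariance and cumulant tensors $\kappa_3,\dots,\kappa_m$. Then, for $\lambda>0$,
\[
\|\ell_m\|_2\le\lambda^{-m}x_m\e^{x_m},\qquad\text{where }x_m=\sum_{j=3}^m\frac{|\kappa_j|}{j!}(\lambda\sqrt m)^j .
\]
\end{lemma}

\begin{proof}
The generating function of the Hermite polynomials gives the identity
\[
\sum_\alpha\E[\varphi_\alpha(\W)]\frac{\mathbf t^\alpha}{\sqrt{\alpha!}}=\exp\Big(\sum_{j\ge3}\frac{\langle\kappa_j,\mathbf t^{\otimes j}\rangle}{j!}\Big)
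\]
between formal power series, up to degree $m$. Write the part of degree $m$ as $\langle F_m,\mathbf t^{\otimes m}\rangle$, with $F_m$ symmetric. Then $\|\ell_m\|_2=\sqrt{m!}\,|F_m|$. The Hilbert--Schmidt norm is multiplicative under tensor products and does not increase under symmetrisation. Hence $|F_m|$ is at most the coefficient of $z^m$ in $\exp(\sum_{j=3}^m|\kappa_j|z^j/j!)-1$. Evaluating this series at $z=\lambda\sqrt m$ gives $|F_m|\le(\lambda\sqrt m)^{-m}(\e^{x_m}-1)$. It remains to use $m!\le m^m$ and $\e^x-1\le x\e^x$.
\end{proof}

\subsection{Approximation theorems for polynomial $g$}

In the three theorems below, $d$ is arbitrary, $g:\R^d\to\R$ is any polynomial of degree $q\ge1$, and $C$ is absolute.

\begin{theorem}\label{main}
Let $\W$ be a random vector in $\R^d$ whose mixed moments of order at most $k$ equal those of $\Z$. Then
\[
\dK(g(\W),g(\Z))\le\frac{Cq\log^2(2q)}{\sqrt k}.
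\]
\end{theorem}

\begin{proof}
Apply Proposition \ref{sandwich} to $t-g$ with $r=1$. Since $\E R_\pm(\W)=\E R_\pm(\Z)$, both $\Prob(g(\W)\le t)$ and $\Prob(g(\Z)\le t)$ lie between $\E R_-(\Z)$ and $\E R_+(\Z)$.
\end{proof}

\begin{theorem}\label{robust}
Let $\W$ have finite moments of order $k$, and let $\ell$ be given by (\ref{defl}). Suppose that either

(i) $a=2$ and $\varepsilon=(q\log(2q))^{1/2}k^{-1/8}$, or

(ii) $a\ge\max\{2,\log k\}$ and $\varepsilon=aq\log(2q)k^{-1/2}$.

\noindent For $t\in\R$, let $G(t)=\Prob(g(\Z)\le t)$. Then
\begin{equation}\label{gram}
\big|\Prob(g(\W)\le t)-G(t)-\E[\mathbf 1(g(\Z)\le t)\,\ell(\Z)]\big|\le C\varepsilon(1+\|\ell\|_a).
\end{equation}
In particular,
\begin{equation}\label{chi}
|\Prob(g(\W)\le t)-G(t)|\le\sqrt{G(t)(1-G(t))}\,\|\ell\|_2+C\varepsilon(1+\|\ell\|_a).
\end{equation}
\end{theorem}

\begin{proof}
Apply Proposition \ref{sandwich} to $t-g$ with $r=a/(a-1)$. In both cases $\|R_+-R_-\|_r\le C\varepsilon$; in case (ii) we use that $1/r=1-1/a$ and $k^{1/a}\le\e$. By (\ref{repr}), $\Prob(g(\W)\le t)$ lies between the two numbers $\E[R_\pm(\Z)(1+\ell(\Z))]$. By H\"older's inequality, each of them is within $C\varepsilon\|1+\ell\|_a$ of $\E[\mathbf 1(g(\Z)\le t)(1+\ell(\Z))]$. This proves (\ref{gram}). Since $\E\ell(\Z)=0$, the Cauchy--Schwarz inequality gives (\ref{chi}).
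\end{proof}

\begin{theorem}\label{cumulants}
Let $\W$ have mean zero and identity covariance. Suppose that, for some $\Delta\ge3$, its cumulant tensors satisfy $|\kappa_j|\le j!\,\Delta^{-(j-2)}$ for $3\le j\le\Delta^2$. Then
\[
\dK(g(\W),g(\Z))\le\frac{Cq\log(2q)(\log\Delta)^{5/2}}{\Delta}.
\]
\end{theorem}

\begin{proof}
Let $a=2\log\Delta$, $\lambda=2\e\sqrt a$ and $k=\lfloor\Delta^2/(4\lambda^6)\rfloor$. If $k=0$, the bound is trivial. For $1\le m\le k$ we have $\lambda\sqrt m\le\Delta/2$, so in Lemma \ref{cumlem}
\[
x_m\le2\lambda^3m^{3/2}/\Delta\le m .
\]
By that lemma and hypercontractivity,
\[
\|\ell\|_2\le\|\ell\|_a\le\sum_{m=1}^k2^{-m}x_m\le\min\{2,C\lambda^3/\Delta\}.
\]
Now use (\ref{chi}) in case (ii), where $\varepsilon\le Caq\log(2q)\lambda^3/\Delta$.
\end{proof}

\begin{remark}
Theorem \ref{main} remains true with $\Sigma^{1/2}\Z$ in place of $\Z$, for any non-negative definite $\Sigma$. Indeed, if $k\ge2$ then $\W$ lies almost surely in the range of $\Sigma$, and a linear change of variables does not increase the degree. The theorem also applies when any $k$ coordinates of $\W$ are independent and standard normal. In the language of \cite{dkn,kanek}, independence of order $Cq^2\log^4(2q)\varepsilon^{-2}$ fools every Gaussian polynomial threshold function of degree $q$ with error $\varepsilon$. We make no claim about the corresponding problem on the discrete cube.
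\end{remark}

\begin{remark}
For $d=q=1$, Theorem \ref{cumulants} recovers, up to the logarithm, the classical bound of order $1/\Delta$ from the method of cumulants \cite{ss}. The order $q/\Delta$ cannot be improved for $q\le\Delta$. To see this, take a standardised symmetric binomial variable, for which $\Delta$ is of order $\sqrt n$, and let $g$ vanish at its $q$ heaviest atoms.
\end{remark}

A similar example, based on Gaussian quadrature, shows that Theorem \ref{main} is optimal apart from the factor $\log^2(2q)$.

\begin{proposition}\label{lower}
For all $k\ge2$ and $q\ge1$, there are a random variable $W$ whose first $k$ moments are standard normal, and a polynomial $g$ of degree at most $q$, such that
\[
\dK(g(W),g(Z))\ge\tfrac18\min\{1,q/\sqrt k\}.
\]
\end{proposition}

\begin{proof}
Let $W$ have the Gauss--Hermite quadrature distribution on the zeros of the Hermite polynomial $H_k$. It matches the first $2k-1$ normal moments. The function $y=H_k(x)\e^{-x^2/4}$ solves $y''+(k+\frac12-\frac14x^2)y=0$. By Sturm's comparison theorem, its zeros are at least $\pi/\sqrt{k+1/2}$ apart. So $[-2,2]$ contains at most $3\sqrt k$ atoms of $W$, and by Chebyshev's inequality they carry mass at least $3/4$. Let $g$ have simple zeros at the $q$ heaviest of these atoms, or at all of them if there are fewer than $q$. Then $\Prob(g(W)=0)\ge\frac14\min\{1,q/\sqrt k\}$, whereas $g(Z)$ has no atoms.
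\end{proof}

\begin{remark}
Smoothness and growth conditions on $g$ cannot replace the polynomial assumption in a dimension-free statement. Let $\W$ have independent coordinates with the quadrature distribution above. Let $f\ge0$ be a non-zero smooth function of compact support that vanishes at the atoms, and put $g(\w)=d^{-1/2}\sum_jf(w_j)$. Then $g(\W)=0$, while $\Prob(g(\Z)=0)\to0$ as $d\to\infty$.
\end{remark}

\subsection{Examples}\label{secex}

\subsubsection{Standardised sums with limited independence}

We return to the vectors studied in \cite{gaunt}. Here the dimension may grow and the summands need not be mutually independent.

\begin{corollary}\label{sums}
Let $3\le k\le n$ and $p\ge2$. Suppose that any $k$ of the variables $X_{ij}$, $1\le i\le n$, $1\le j\le d$, are independent, that their first $p$ moments are standard normal, and that $\E\exp(|X_{ij}|/b)\le2$. Let $W_j=n^{-1/2}\sum_iX_{ij}$. Then, for every polynomial $g$ of degree $q\ge1$,
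\[
\dK(g(\W),g(\Z))\le C_{p,b}\bigg\{\frac{q\log(2q)(\log k)^{5/2}}{\sqrt k}+\frac{\sqrt d\,(\log k)^{(p+1)/2}}{n^{(p-1)/2}}\bigg\},
\]
where $C_{p,b}$ depends only on $p$ and $b$.
\end{corollary}

\begin{proof}
In this proof, constants may depend on $p$ and $b$. Let $a=2\log k$, $\lambda=4\e\sqrt a$ and $k'=\lfloor ck/\lambda^6\rfloor$, with $c$ small. We may assume that $k'\ge1$, and we use Theorem \ref{robust}(ii) with $k'$ in place of $k$. The polynomial $\ell$ depends only on moments of order at most $k$, so it can be computed as if the $X_{ij}$ were mutually independent.

Cauchy's estimate for $\log\E\e^{zX_{ij}}$ on $|z|\le1/(2b)$ shows that the $l$-th cumulant of $W_j$ is at most $l!(2b)^ln^{1-l/2}$ in absolute value. It vanishes for $3\le l\le p$. Thus, when Lemma \ref{cumlem} is applied to the single variable $W_j$, we have
\[
x_m\le2n\big(2b\lambda\sqrt{m/n}\big)^{p+1}\le m,\qquad1\le m\le k',
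\]
provided that $c$ is small enough. It follows that
\[
\sum_{m=1}^{k'}(4a)^m(\E\varphi_m(W_j))^2\le\sum_{m=1}^{k'}4^{-m}x_m^2\le Ca^{p+1}n^{1-p}=:y .
\]
We may assume that $dy\le1$. Since $\E\varphi_\alpha(\W)=\prod_j\E\varphi_{\alpha_j}(W_j)$, we get $\sum_{m=1}^{k'}(4a)^m\|\ell_m\|_2^2\le\e^{dy}-1\le2dy$. Hypercontractivity and the Cauchy--Schwarz inequality give $\|\ell\|_a\le\sqrt{dy}$, and (\ref{chi}) completes the proof.
\end{proof}

With $k=n$ and $q$ fixed, the approximation is valid for $d$ up to $n^{p-1}$, apart from logarithms. This range cannot be enlarged when $q\ge p+1$. Take i.i.d.\ summands whose $(p+1)$-th moment is not normal, and let $g(\w)=\sum_jH_{p+1}(w_j)$. The means of $g(\W)$ and $g(\Z)$ differ by a constant multiple of $dn^{-(p-1)/2}$, and both variances are $O(d)$. So the distance tends to one if $d/n^{p-1}\to\infty$.

\subsubsection{Joint distributions}

\begin{corollary}
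Let $\W$ be as in Theorem \ref{main}, and let $g_1,\dots,g_m$ be non-constant polynomials whose degrees add up to $q$. Then, for all $t_1,\dots,t_m\in\R$,
\[
\big|\Prob(g_i(\W)\le t_i\text{ for all }i)-\Prob(g_i(\Z)\le t_i\text{ for all }i)\big|\le\frac{Cq\log^2(2q)}{\sqrt k}.
\]
\end{corollary}

\begin{proof}
The indicator of the event is the pointwise limit, as $s\downarrow0$, of
\[
\prod_{i=1}^m\frac{1+\sgn(t_i+s-g_i)}2=2^{-m}\sum_{I\subseteq\{1,\dots,m\}}\sgn\prod_{i\in I}(t_i+s-g_i).
\]
The right-hand side is an average of signs of polynomials of degree at most $q$. Apply Theorem \ref{main} to each non-constant term.
\end{proof}

\subsubsection{Tests based on polynomial statistics}

Suppose that we wish to test the null hypothesis that an observation has the law of $\Z$ against the alternative that it has the law of $\W$. The polynomial $1+\ell$ of (\ref{defl}) is known as the low-degree likelihood ratio. Bounds on $\|\ell\|_2$ are widely used as evidence that a testing problem is computationally hard; see the survey \cite{wein}. By (\ref{repr}), such a bound controls the mean of a polynomial statistic. It does not directly control the test that compares the statistic with a threshold. Lower bounds against such tests were proved for non-Gaussian component analysis and related problems in \cite{dklp}. Theorem \ref{robust} supplies them for an arbitrary alternative.

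\begin{corollary}
Consider a sequence of such testing problems, in any dimensions, and tests that reject when $g>t$. Let $g$ have degree $q$, let $\ell$ be given by (\ref{defl}), and suppose that $q^4\log^4(2q)=o(k)$.

(i) If $\|\ell\|_2$ is bounded and the size of the test tends to zero, then so does its power.

(ii) If $\|\ell\|_2\to0$, then the difference between power and size tends to zero.
\end{corollary}

\begin{proof}
In case (i) of Theorem \ref{robust} we have $\varepsilon\to0$, and the size of the test is $1-G(t)$. Both statements follow from (\ref{chi}).
\end{proof}

\end{document}
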